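# Nested Bethe Ansatz and the String Hypothesis in the Thermodynamic Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** The thermodynamic limit of the eigenstates of the periodic $\mathfrak{gl}_N$-invariant spin chain is studied without any ansatz for the Bethe roots. For every $N$ and every sequence of eigenstates, the limiting conserved charges are shown to come from a nonnegative solution of the Bethe–Takahashi equations. For the Heisenberg chain the string hypothesis is proved for all eigenstates of macroscopic total spin: in any bounded region, all but an arbitrarily small fraction of the Bethe roots form strings with exponentially small deviations. The same is proved for every $N$ under explicit non-degeneracy conditions.

## 1 Introduction

The algebraic Bethe ansatz expresses scalar products and correlation functions through Bethe roots. To turn such expressions into integrals for an infinite chain, as was done for $\mathfrak{gl}_2$ in [KMT], one must know how the roots are distributed when the length $L$ tends to infinity. This limit also motivates the study of scalar products [BPR] for the nested Bethe vectors of [KR].

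Since Bethe [Be], the accepted answer has been the *string hypothesis*. It says that the roots gather into vertical strings $x+\frac i2(s+1-2j)$, $j=1,\dots,s$, with real centres $x$ and deviations exponentially small in $L$. The densities of strings and holes then obey the Bethe–Takahashi equations [Ta, Ga]. The thermodynamic Bethe ansatz, and the formulas for correlation functions in excited states [MP], are built on this picture.

Taken literally, the hypothesis is false. Finitely many roots can form other patterns [Wo, BVV, EKS], and roots of size comparable to $L$ can lie on curved arcs [Su]. It has been argued heuristically that it nevertheless describes the thermodynamics at nonzero field or temperature [TW]. To our knowledge, the rigorous results on the distribution of roots in these chains concern real roots in rank one, for ground states and states close to them [DS, Ko, DKKMT].

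This article treats arbitrary eigenstates and has three main results.

- Theorem 4.1 derives the Bethe–Takahashi equations, with nonnegative densities, for every sequence of eigenstates of the $\mathfrak{gl}_N$ chain.
- Theorem 5.1 proves that the roots of all nesting levels form strings with these densities and with exponential accuracy, provided the limit is non-degenerate and polarized.
- Theorem 5.2 proves the string hypothesis for the Heisenberg chain, uniformly over all eigenstates of total spin at least $\varepsilon L$.

The statements about roots allow the two kinds of exceptions recalled above. At zero magnetization we obtain Theorem 4.1, but not the statement about the roots themselves.

We study the fused transfer matrices first and the roots afterwards. The use of their functional relations and analyticity strips goes back to [Pe, KP]. Their approximate unitarity was established in the Hilbert–Schmidt sense in [IMP]. The dictionary between their eigenvalues and string densities was found in [IQDB], assuming the string hypothesis. Our argument runs in the opposite direction. Unitarity of the L-operators and the T-system give a bound that holds in every eigenstate. Potential theory turns this bound into linear equations, and a maximum principle shows that their solution is nonnegative.

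## 2 Transfer matrices and Bethe roots

### 2.1 L-operators for rectangular representations

Fix $N\ge2$. The Hamiltonian is $H=\sum_{j=1}^LP_{j,j+1}$ on $(\mathbb C^N)^{\otimes L}$, where $P$ is the permutation and $L+1\equiv1$.

A *node* is a pair $(a,s)$ with $1\le a\le N-1$ and $s\ge1$. Let $W_{a,s}$ be the unitary irreducible $\mathfrak{gl}_N$-module whose Young diagram has $a$ rows of length $s$, and let $d_{a,s}$ be its dimension. The operator $\mathcal P=\sum e_{jk}\otimes e_{kj}$ on $W_{a,s}\otimes\mathbb C^N$ is Hermitian, with eigenvalues $s$ and $-a$. Hence

$$
\mathrm L_{a,s}(z)=\frac{z+i\mathcal P+\frac i2(a-s)}{z+\frac i2(a+s)}
$$

is unitary for real $z$ and is a contraction for $\operatorname{Im}z\ge0$. The transfer matrices $\operatorname{tr}_{W_{a,s}}\mathrm L^{(L)}_{a,s}(z)\cdots\mathrm L^{(1)}_{a,s}(z)$ commute with each other and with $\mathfrak{gl}_N$.

By an *eigenstate* we mean a joint eigenvector of the transfer matrices which is a $\mathfrak{gl}_N$ highest weight vector. We denote its weight by $\lambda$ and its eigenvalues by $t_{a,s}(z)$. From the definition,

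$$
t_{a,s}(z)=\frac{d_{a,s}\,p_{a,s}(z)}{\big(z+\frac i2(a+s)\big)^L},\qquad |p_{a,s}(z)|\le\big(|z|+\tfrac{a+s}2\big)^L, \tag{2.1}
$$

where $p_{a,s}$ is monic of degree $L$, and

$$
|t_{a,s}(z)|\le d_{a,s}\qquad\text{for }\operatorname{Im}z\ge0. \tag{2.2}
$$

At $z=0$ the transfer matrix of the node $(1,1)$ is the translation, so $|t_{1,1}(0)|=1$. The logarithmic derivatives of $t_{1,1}$ at $0$ are the eigenvalues of the local conserved charges. In particular, the energy is $E=L+i(\log t_{1,1})'(0)$.

The eigenvalues satisfy the T-system [KNS]

$$
t_{a,s}(z+\tfrac i2)\,t_{a,s}(z-\tfrac i2)=t_{a,s-1}(z)\,t_{a,s+1}(z)+t_{a-1,s}(z)\,t_{a+1,s}(z), \tag{2.3}
$$

with $t_{a,0}=t_{N,s}=1$ and $t_{0,s}(z)=\big((z-\frac{is}2)/(z+\frac{is}2)\big)^L$.

### 2.2 Eigenvalues in terms of Bethe roots

By [MTV2], every eigenstate corresponds to an $N$-dimensional space of polynomials. It is the kernel of the difference operator built from the $t_{a,1}$, and its centred discrete Wronskian with step $i$ is proportional to $z^L$. By [MTV1], this space has a real basis.

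Let $Q_a$ be the monic centred Wronskian of the $N-a$ basis polynomials of lowest degrees. It is a real polynomial of degree $\lambda_{a+1}+\dots+\lambda_N$, with $Q_0=z^L$ and $Q_N=1$. Its zeros are the *Bethe roots* of level $a$. Put

$$
Y_{a,s}(z)=\frac{Q_a(z-\frac{is}2)}{Q_a(z+\frac{is}2)},\qquad A_{a,s}=\frac{Y_{a,s-1}Y_{a,s+1}}{Y_{a-1,s}Y_{a+1,s}},\qquad A_{a,0}=1 .
$$

The tableau formula for the eigenvalues [BR, KNS] reads

$$
t_{a,s}(z)=Y_{a,s}(z)\sum_{T}\prod_{j=1}^a\prod_{b=j}^{N-1}A_{b,n_{jb}}\Big(z+\tfrac i2(a+b+1-2j+s-n_{jb})\Big)^{-1}. \tag{2.4}
$$

Here $T$ runs over the semistandard tableaux of shape $a\times s$ with entries $1,\dots,N$, and $n_{jb}$ is the number of entries greater than $b$ in row $j$. We use two features of this formula.

**(A)** One tableau gives the *top term* $Y_{a,s}(z)$. Every other term is $Y_{a,s}(z)$ times a nonempty product of factors $A_{b,n}(z+\frac{ik}2)^{-1}$ with $n,k\ge1$.

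**(B)** For $s=1$, every term other than the top one is a Laurent monomial in the $Y_{b,1}(z+\frac{ik}2)$ with $1\le k\le N$. Indeed, it contains $A_{a,1}(z+\frac i2)^{-1}$ exactly once, and this factor cancels $Y_{a,1}(z)$.

### 2.3 Strings and Bethe–Takahashi equations

For $n>0$ let

$$
c_n(x)=\frac1{2\pi}\frac{n}{x^2+n^2/4},\qquad k_n(z)=\log\left|\frac{z+in/2}{z-in/2}\right|,\qquad r(x)=\frac1{2\cosh\pi x}.
$$

Let $c_0$ be the delta function and $k_0=0$. We write $z=x+iy$. For $n>0$ we have $\partial_yk_n=2\pi c_n$ on the real axis. Moreover $\int r=\frac12$, and

$$
r*(c_{n-1}+c_{n+1})=c_n\qquad(n\ge1). \tag{2.5}
$$

For positive integers $s,t$ we write $s\circ t=\{|s-t|+1,\,|s-t|+3,\,\dots,\,s+t-1\}$.

**Definition 2.1.** A *macrostate* is a family of bounded nonnegative functions $\rho_{a,s}$, $\rho^h_{a,s}$ on $\mathbb R$, with $\sum_ss\int\rho_{a,s}\le1$, which satisfies the Bethe–Takahashi equations

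$$
\tau_{a,s}:=\rho_{a,s}+\rho^h_{a,s}=\sigma_{a-1,s}+\sigma_{a+1,s}-\sigma_{a,s-1}-\sigma_{a,s+1}, \tag{2.6}
$$

$$
\sigma_{a,s}=\sum_{t\ge1}\sum_{n\in s\circ t}c_n*\rho_{a,t},\qquad\sigma_{0,s}=c_s,\qquad\sigma_{N,s}=\sigma_{a,0}=0. \tag{2.7}
$$

A node is *active* if $\tau_{a,s}\not\equiv0$. The macrostate is *non-degenerate* if all nodes are active.

The functions $\rho_{a,s}$ and $\rho^h_{a,s}$ are the densities of strings and of holes of level $a$ and length $s$. Non-degeneracy holds, for instance, if holes of every type are present.

Let $\mu^\circ_a$ be the distribution of roots predicted by a macrostate. It is the sum, over $s$ and $j=1,\dots,s$, of the measures $\rho_{a,s}(x)\,dx$ placed on the lines $\operatorname{Im}z=\frac12(s+1-2j)$. Put

$$
w^\circ_{a,s}(z)=\int k_s(z-\zeta)\,d\mu^\circ_a(\zeta)=\sum_{t\ge1}\sum_{n\in s\circ t}\int k_n(z-\xi)\,\rho_{a,t}(\xi)\,d\xi , \tag{2.8}
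$$

together with $w^\circ_{0,s}=k_s$ and $w^\circ_{N,s}=w^\circ_{a,0}=0$.

We call a function *odd* if it changes sign under $z\mapsto\bar z$. The function (2.8) is odd, continuous, and bounded on horizontal strips. It is harmonic away from the lines $\operatorname{Im}z=\pm\frac12,\pm1,\dots$, and $\partial_yw^\circ_{a,s}=2\pi\sigma_{a,s}$ on the real axis.

## 3 Thermodynamic limit of the eigenvalues

### 3.1 Limiting functions

We use the following facts [Hö, Theorem 4.1.9]. Let $\phi_L$ be subharmonic functions on a domain, locally uniformly bounded above. Either they tend to $-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $\phi$. Along this subsequence, $\limsup\phi_L\le\phi$ everywhere. Finally, if $\limsup\phi_L\le h$ almost everywhere with $h$ continuous, then $\phi_L\le h+o(1)$ uniformly on compact sets. We refer to the last statement as Hartogs' lemma.

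Take any sequence of eigenstates with $L\to\infty$. These facts apply to $L^{-1}\log|p_{a,s}|$ by (2.1). The limit $-\infty$ is excluded, because a monic polynomial has maximum modulus at least $1$ on the unit circle. After passing to a diagonal subsequence, the limits

$$
g_{a,s}(z)=-\lim_{L\to\infty}\frac1L\log|t_{a,s}(z)|
$$

exist in $L^1_{\rm loc}(\mathbb C)$ and almost everywhere, for all nodes.

The function $g_{a,s}$ is superharmonic for $\operatorname{Im}z>-1$. Its Riesz measure $\nu_{a,s}$ there is the limiting distribution of the zeros of $t_{a,s}$, and has mass at most $1$. By (2.2), $g_{a,s}\ge0$ in the upper half-plane. On the boundary of the set of nodes, $g_{0,s}=k_s$ and $g_{N,s}=g_{a,0}=0$.

For a fixed node put

$$
G(z)=g_{a,s}(z+\tfrac i2)+g_{a,s}(z-\tfrac i2),\qquad U=g_{a,s-1}+g_{a,s+1},\qquad V=g_{a-1,s}+g_{a+1,s}.
$$

These functions are superharmonic for $\operatorname{Im}z>-\frac12$. By (2.3), almost everywhere

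$$
G\ge\min(U,V),\qquad\text{with equality where }U\ne V. \tag{3.1}
$$

Recall that an equality or inequality between superharmonic functions which holds almost everywhere on an open set holds everywhere on it.

### 3.2 Regular and singular nodes

Let $\Sigma$ be the strip $|\operatorname{Im}z|<\frac12$.

**Proposition 3.1.** *For each node, either $g_{a,s}$ is odd and harmonic in $\Sigma$, or $g_{a,s}>0$ on the whole real axis. For the node $(1,1)$ the first alternative holds.*

*Proof.* The rational function

$$
I_{a,s}(z)=t_{a,s}(z)\,\overline{t_{a,s}(\bar z)}
$$

has no poles in the closed strip and is bounded at infinity. For real $x$,

$$
|I_{a,s}(x\pm\tfrac i2)|=|t_{a,s}(x+\tfrac i2)\,t_{a,s}(x-\tfrac i2)|.
$$

By (2.3) and (2.2), this is bounded by a constant independent of $L$ and of the eigenstate. By the maximum principle, $I_{a,s}$ is bounded by the same constant in $\Sigma$.

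Hence the superharmonic function $g_{a,s}(z)+g_{a,s}(\bar z)$ is nonnegative in $\Sigma$. It is therefore positive everywhere or identically zero. In the latter case $g_{a,s}$ is odd, so it is both superharmonic and subharmonic. Finally, $|t_{1,1}(0)|=1$ gives $g_{1,1}(0)\le0$. ∎

**Definition 3.2.** A node is *regular* in the first case of Proposition 3.1, and *singular* in the second. The boundary pairs $(0,s)$, $(N,s)$ and $(a,0)$ count as regular.

For a regular node, the Riesz decomposition in the upper half-plane gives

$$
g_{a,s}(z)=\int_{\eta\ge1/2}k_{2\eta}(z-\xi)\,d\nu_{a,s}(\xi+i\eta). \tag{3.2}
$$

A priori there could be an additional term $c\operatorname{Im}z$ with $c\ge0$. However, $\log|z+\frac i2(a+s)|-g_{a,s}(z)$ is subharmonic in $\mathbb C$ and is at most $\log(|z|+\frac{a+s}2)$. If $c>0$, its circular means would tend to $-\infty$, which is impossible.

For a regular node we define

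$$
\sigma_{a,s}=\int c_{2\eta}(\cdot-\xi)\,d\nu_{a,s},\qquad\kappa_{a,s}=\int(c_{2\eta-1}+c_{2\eta+1})(\cdot-\xi)\,d\nu_{a,s},
$$

where the integrals are over $\eta\ge\frac12$. Formula (2.7) for these $\sigma_{a,s}$ will be proved in Section 4. By (3.2) and (2.5),

$$
2\pi\sigma_{a,s}=\partial_yg_{a,s}\big|_{y=0},\qquad\sigma_{a,s}=r*\kappa_{a,s},\qquad\sigma_{a,s}\ge0,\qquad\int\sigma_{a,s}\le1 . \tag{3.3}
$$

Let $\nu^\pm_{a,s}$ be the restrictions of $\nu_{a,s}$ to the lines $\operatorname{Im}z=\pm\frac12$, viewed as measures on $\mathbb R$. Whenever the terms are defined, put

$$
u_{a,s}=\sigma_{a,s-1}+\sigma_{a,s+1},\qquad v_{a,s}=\sigma_{a-1,s}+\sigma_{a+1,s}.
$$

### 3.3 The T-system near the real axis

**Proposition 3.3.** *For a regular node $(a,s)$, one of the following holds.*

1. *One of $(a,s\pm1)$ is singular, both $(a\pm1,s)$ are regular, and $\kappa_{a,s}=v_{a,s}$.*
2. *One of $(a\pm1,s)$ is singular, both $(a,s\pm1)$ are regular, and $\kappa_{a,s}=u_{a,s}$.*
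3. *All four neighbours are regular, and*

$$
\kappa_{a,s}=\min(u_{a,s},v_{a,s})+\nu^+_{a,s},\qquad\nu^+_{a,s}+\nu^-_{a,s}=|v_{a,s}-u_{a,s}|. \tag{3.4}
$$

*Proof.* We drop the indices. By oddness, (3.2) holds for $\operatorname{Im}z>-\frac12$. So in the upper half-plane

$$
G(z)=\int(k_{2\eta-1}+k_{2\eta+1})(z-\xi)\,d\nu .
$$

For $y>0$, the function $k_n(x+iy)/(2\pi y)$ of $x$ is nonnegative, with integral $\min(1,\frac n{2y})$. As $y\downarrow0$ it tends to $c_n$ if $n>0$, and it is zero if $n=0$. Therefore

$$
\frac{G(\cdot+iy)}{2\pi y}\longrightarrow\kappa-\nu^+\qquad\text{weakly as }y\downarrow0. \tag{3.5}
$$

Since $G$ is lower semicontinuous, (3.5) shows that it cannot be positive at a real point. Note also that the part of the Riesz measure of $G$ carried by the real axis is $\nu^++\nu^-$.

If both pairs of neighbours contained a singular node, then $U$ and $V$ would be positive on the axis. By (3.1) so would $G$, which is impossible.

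If only the pair $(a,s\pm1)$ contains a singular node, then $U>V$ in a neighbourhood of the axis. There $G=V$ is harmonic, so $\nu^+=0$, and (3.5) gives $\kappa=v$. This is case 1. Case 2 is symmetric.

Now let all neighbours be regular, so that $U$ and $V$ are odd and harmonic in $\Sigma$. If $U\not\equiv V$, then $U\ne V$ almost everywhere, and $G=\min(U,V)$ in $\Sigma$. If $U\equiv V$, then $G-U$ is a nonnegative superharmonic function which is not positive on the axis, so it vanishes. Thus $G=\min(U,V)$ in both cases. The first relation in (3.4) now follows from (3.5). The second is the jump of $\partial_yG$ across the axis. ∎

## 4 Bethe–Takahashi equations for arbitrary eigenstates

### 4.1 The macrostate of a sequence of eigenstates

**Theorem 4.1.** *Every sequence of eigenstates with $L\to\infty$ has a subsequence for which there is a macrostate with the following properties. For every active node,*

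$$
-\frac1L\log|t_{a,s}|\longrightarrow w^\circ_{a,s}\qquad\text{in }L^1_{\rm loc}(\Sigma). \tag{4.1}
$$

*The node $(1,1)$ is active, and the densities of all local charges converge:*

$$
\frac1{2\pi iL}(\log t_{1,1})^{(n+1)}(0)\longrightarrow\sum_{s\ge1}(c_s*\rho_{1,s})^{(n)}(0),\qquad n\ge0. \tag{4.2}
$$

The proof is given in the next subsection. Formulas (4.1) and (4.2) are what one obtains by assuming that the roots form exact strings and keeping only the top term of (2.4).

**Example 4.2.** For $n=0$, formula (4.2) says that

$$
\frac EL\longrightarrow1-2\pi\sigma_{1,1}(0)=1-\sum_s\int\frac{s\,\rho_{1,s}(x)\,dx}{x^2+s^2/4}.
$$

For $N=2$, equations (2.6) and (2.7) give $\sigma_{1,1}=r*(c_1-\rho^h_{1,1})$. The limit is then $1-2\ln2+2\pi\int r\rho^h_{1,1}$. This is the ground state energy density plus the energy of the holes.

### 4.2 Proof of Theorem 4.1

We work along the subsequence chosen in Section 3.1.

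*Filling functions.* By Proposition 3.3, each regular node has a measurable function $\vartheta_{a,s}:\mathbb R\to[0,1]$ such that

$$
\kappa_{a,s}=\vartheta_{a,s}v_{a,s}+(1-\vartheta_{a,s})u_{a,s},\qquad\sigma_{a,s}=r*\kappa_{a,s}. \tag{4.3}
$$

We take $\vartheta_{a,s}\equiv1$ in case 1 and $\vartheta_{a,s}\equiv0$ in case 2.

At singular nodes we put $\vartheta_{a,s}\equiv1$ and define $\sigma_{a,s}$ and $\kappa_{a,s}$ by (4.3). For each $s$ this is a finite system $\sigma_{a,s}=r*(\sigma_{a-1,s}+\sigma_{a+1,s})$, in which the values at regular nodes are given. Its Neumann series converges in $L^1$, because $\int r=\frac12$ and the adjacency matrix of a path has norm less than $2$. The solution is nonnegative. Its integrals are linear in $a$ between regular nodes, so they are at most $1$.

For all nodes we now define

$$
\tau=v-u,\qquad\rho=\vartheta\tau=\kappa-u,\qquad\rho^h=(1-\vartheta)\tau=v-\kappa .
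$$

Then (2.6) holds and $\|\tau_{a,s}\|_1\le4$, but the sign of $\tau$ is not yet known. By (4.3),

$$
\begin{aligned}
r*\rho_{a,s}&=\sigma_{a,s}-r*(\sigma_{a,s-1}+\sigma_{a,s+1}),\\
r*\rho^h_{a,s}&=r*(\sigma_{a-1,s}+\sigma_{a+1,s})-\sigma_{a,s}.
\end{aligned} \tag{4.4}
$$

Put $\sigma_{0,0}=\sigma_{N,0}=0$. By (2.5), the first relation also holds for $a=0$ and $a=N$, with $\rho_{0,s}=\delta_{s1}c_0$ and $\rho_{N,s}=0$. The second also holds for $s=0$, with $\rho^h_{a,0}=0$. Add the first relation at $(a\pm1,s)$ and the second at $(a,s\pm1)$. The terms $\sigma_{a\pm1,s\pm1}$ cancel, and we get

$$
\tau_{a,s}=\delta_{a1}\delta_{s1}\,r+(\mathcal K\tau)_{a,s}, \tag{4.5}
$$

where

$$
(\mathcal Kf)_{a,s}=r*\sum_\pm\Big[(\vartheta f)_{a\pm1,s}+\big((1-\vartheta)f\big)_{a,s\pm1}\Big].
$$

Terms whose index is not a node are omitted here.

*A maximum principle.* We claim that

$$
0\le f\le\mathcal Kf\quad\text{and}\quad\sup_{a,s}\|f_{a,s}\|_1<\infty\qquad\text{imply}\qquad f=0. \tag{4.6}
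$$

Let $\alpha_{a,s}=\int(\vartheta f)_{a,s}$ and $\beta_{a,s}=\int((1-\vartheta)f)_{a,s}$, extended by zero outside the set of nodes. Integration gives

$$
2\alpha_{a,s}+2\beta_{a,s}\le\alpha_{a-1,s}+\alpha_{a+1,s}+\beta_{a,s-1}+\beta_{a,s+1}.
$$

Summing over $a$ shows that $s\mapsto\sum_a\beta_{a,s}$ is convex. This sequence is nonnegative, bounded, and zero at $s=0$, so it vanishes. Then $a\mapsto\alpha_{a,s}$ is convex, nonnegative, and zero at $a=0$ and $a=N$. So it vanishes too, which proves (4.6).

*Positivity.* The operator $\mathcal K$ preserves positivity. By (4.5), the negative part of $\tau$ satisfies the hypothesis of (4.6). Hence $\tau$, $\rho$ and $\rho^h$ are nonnegative. Equation (4.5) also shows that they are bounded and that $(1,1)$ is active.

*Active nodes are regular.* Let $f=\tau$ at singular nodes and $f=0$ at regular ones. By the choice of $\vartheta$ in cases 1 and 2, a regular neighbour contributes nothing to $\mathcal K\tau$ at a singular node. The source term of (4.5) sits at a regular node. Hence $f\le\mathcal Kf$, and $f=0$ by (4.6).

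*Formula (2.7).* Fix $a$, and regard the first relation in (4.4) as a system for $(\sigma_{a,s})_{s\ge1}$ with nonnegative source $r*\rho_{a,s}$. Iteration produces its minimal nonnegative solution. Any other nonnegative solution differs from the minimal one by a family whose integrals are proportional to $s$. So a nonnegative solution with bounded integrals is minimal.

This applies to $\sigma_{a,s}$. It also applies to $\sum_{n\in s\circ t}c_n$, which by (2.5) solves the system with source $\delta_{st}\,r$. Formula (2.7) follows by superposition. Integrating it gives $\sum_t\min(s,t)\int\rho_{a,t}\le1$ for all $s$. Thus we have constructed a macrostate.

*The limits.* At an active node, $g_{a,s}$ and $w^\circ_{a,s}$ are odd and harmonic in $\Sigma$, with the same normal derivative on the axis. So they coincide, which is (4.1).

Finally, $I_{1,1}$ is uniformly bounded in $\Sigma$ and $I_{1,1}(0)=1$. Hence $t_{1,1}$ has no zeros in a disc around $0$ which does not depend on $L$. In this disc (4.1) is a convergence of harmonic functions, and it may be differentiated. This gives (4.2). ∎

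### 4.3 Continuation to the upper half-plane

Put

$$
\Delta^\circ_{a,s}=w^\circ_{a-1,s}+w^\circ_{a+1,s}-w^\circ_{a,s-1}-w^\circ_{a,s+1}.
$$

In the upper half-plane this function is continuous, except that for $a=1$ it tends to $+\infty$ at $is/2$.

**Proposition 4.3.** *Let the macrostate of Theorem 4.1 be non-degenerate. Then, for all nodes:*

1. *$\tau_{a,s}>0$ on $\mathbb R$, $\nu^+_{a,s}=\rho_{a,s}$ and $\nu^-_{a,s}=\rho^h_{a,s}$;*
2. *$\Delta^\circ_{a,s}>0$ for $\operatorname{Im}z>0$;*
3. *$g_{a,s}=w^\circ_{a,s}$ for $\operatorname{Im}z>-\frac12$.*

*Proof.* All nodes are regular. By (4.5), $\tau_{a,s}=r*\gamma_{a,s}$ with a nonzero finite positive measure $\gamma_{a,s}$. Together with (3.4), this gives part 1.

In $\Sigma$ the function $\Delta^\circ_{a,s}$ is odd and harmonic, with normal derivative $2\pi\tau_{a,s}$. Hence

$$
\Delta^\circ_{a,s}(x+iy)=\int\operatorname{artanh}\left(\frac{\sin\pi y}{\cosh\pi(x-\xi)}\right)d\gamma_{a,s}(\xi).
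$$

This is positive and increasing in $y$ for $0<y<\frac12$. So $\Delta^\circ_{a,s}(x+\frac i2)$ is locally bounded below by a positive constant.

From (2.8) we have $\Delta^\circ_{a,s}(z)=\sum_{j=1}^s\Delta^\circ_{a,1}\big(z+\frac i2(s+1-2j)\big)$. Using oddness, we obtain for real $x\ne0$ and integer $t\ge1$

$$
\Delta^\circ_{a,s}(x+\tfrac{it}2)=\sum_{n\in s\circ t}\Delta^\circ_{a,1}(x+\tfrac{in}2)=\sum_{n\in s\circ t}\Delta^\circ_{a,n}(x+\tfrac i2).
$$

The second equality is the first one with $t=1$, applied to each term. Thus $\Delta^\circ_{a,s}$ is positive on all the lines $\operatorname{Im}z=t/2$. Between these lines it is harmonic and bounded below, so the minimum principle gives part 2.

For part 3, suppose that $g=w^\circ$ at all nodes for $-\frac12<\operatorname{Im}z<\frac t2$. This is true for $t=1$. For $0<\operatorname{Im}z<\frac t2$ we then have $V-U=\Delta^\circ_{a,s}>0$, so $G=U$ by (3.1). On the other hand,

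$$
w^\circ_{a,s}(z+\tfrac i2)+w^\circ_{a,s}(z-\tfrac i2)=w^\circ_{a,s-1}(z)+w^\circ_{a,s+1}(z).
$$

Hence $g_{a,s}(z+\frac i2)=w^\circ_{a,s}(z+\frac i2)$ for these $z$. Both functions are superharmonic, so the statement holds with $t+1$ in place of $t$. ∎

## 5 The string hypothesis

### 5.1 Strings of Bethe roots

A *$\delta$-string* of length $s$ is a collection of $s$ Bethe roots $\zeta_1,\dots,\zeta_s$ of one level such that, for some real $x$,

$$
\big|\zeta_j-x-\tfrac i2(s+1-2j)\big|\le e^{-\delta L},\qquad j=1,\dots,s.
$$

Roots are always counted with multiplicity.

Take a sequence as in Theorem 4.1. Passing to a further subsequence, we may assume that the counting measures of the roots of level $a$, divided by $L$, converge vaguely to a measure $\mu_a$ on $\mathbb C$. Let $m_a=\mu_a(\mathbb C)$, and put $m_0=1$ and $m_N=0$.

**Theorem 5.1.** *Suppose that the macrostate is non-degenerate and that*

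$$
2m_a<m_{a-1}+m_{a+1},\qquad a=1,\dots,N-1. \tag{5.1}
$$

*Then $\mu_a=\mu^\circ_a$ for all $a$. Moreover, for any $\varepsilon,R>0$ there is $\delta>0$ such that, for large $L$, all but at most $\varepsilon L$ of the Bethe roots in the disc $|z|\le R$ belong to disjoint $\delta$-strings.*

If no macroscopic fraction of the roots escapes to infinity, condition (5.1) says that all the differences $\lambda_a-\lambda_{a+1}$ are of order $L$.

For $N=2$, both hypotheses follow from a condition on the total spin $\frac12(\lambda_1-\lambda_2)$ alone.

**Theorem 5.2.** *Let $N=2$ and $\varepsilon,R>0$. There are $\delta>0$ and $L_0$ such that the following holds for every $L\ge L_0$ and every eigenstate of total spin at least $\varepsilon L$. All but at most $\varepsilon L$ of the Bethe roots in the disc $|z|\le R$ belong to disjoint $\delta$-strings.*

*Moreover, every vague limit of the root distributions of such states is the measure $\mu_1^\circ$ of a non-degenerate macrostate.*

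Theorem 5.1 is proved in Sections 5.2 and 5.3, and Theorem 5.2 in Section 5.4.

### 5.2 Distribution of the roots

Let $\chi(z,\zeta)=\log|z-\zeta|-\frac12\log(1+|\zeta|^2)$. For a disc $D$, the map $\zeta\mapsto\chi(\cdot,\zeta)\in L^1(D)$ is continuous, and

$$
\|\chi(\cdot,\zeta)\|_{L^1(D)}\le\frac{C_D}{1+|\zeta|}. \tag{5.2}
$$

Rescale $Q_a$ so that $\log|Q_a(z)|=\sum_\zeta\chi(z,\zeta)$, the sum being over its roots. Then

$$
\frac1L\log|Q_a(z)|\longrightarrow q_a(z)=\int\chi(z,\zeta)\,d\mu_a(\zeta)
$$

in $L^1_{\rm loc}$, and almost everywhere along a subsequence. We have $q_a(\bar z)=q_a(z)$, $q_0=\log|z|$ and $q_N=0$. Put

$$
w_{a,s}(z)=q_a(z+\tfrac{is}2)-q_a(z-\tfrac{is}2),
$$

and define $\Delta_{a,s}$ from $w$ as $\Delta^\circ_{a,s}$ was defined from $w^\circ$. Thus, almost everywhere,

$$
|Y_{a,s}|=e^{-Lw_{a,s}+o(L)},\qquad|A_{a,s}|^{-1}=e^{-L\Delta_{a,s}+o(L)}.
$$

**Lemma 5.3.** *There are integers $y_n\to\infty$ and constants $C_{a,n}$ such that, for all $a$ and almost all $z$,*

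$$
y_n\big(q_a(z+iy_n)-C_{a,n}\big)\longrightarrow m_a\operatorname{Im}z .
$$

*Proof.* Up to a constant, $q_a(z+iy)=\int\chi(z,\zeta-iy)\,d\mu_a(\zeta)$. Fix a disc $D$. Let $\Phi_M(\zeta)$ be the average, over the integers $M<y\le2M$, of the norm of $y\chi(z,\zeta-iy)-\operatorname{Im}z$ in $L^1(D)$.

For fixed $\zeta$, $\Phi_M(\zeta)\to0$ as $M\to\infty$. By (5.2), $\Phi_M=O(\log M)$ on the annulus $\Gamma_M=\{M/2\le|\zeta|\le4M\}$, and $\Phi_M=O(1)$ outside it.

Let $\mu=\sum_a\mu_a$. The series $\sum_j\mu(\Gamma_{2^j})$ converges, so $\mu(\Gamma_M)\log M\to0$ along some sequence of $M$. Along this sequence $\int\Phi_M\,d\mu\to0$. This gives integers $y$ along which the convergence holds in $L^1(D)$ for all $a$. It remains to exhaust $\mathbb C$ by discs and pass to a subsequence converging almost everywhere. ∎

We now prove the first assertion of Theorem 5.1. Take $z$ with $\operatorname{Im}z>-\frac12$ such that the almost-everywhere statements above hold at all the points $z_k=z+\frac{ik}2$, $k\in\mathbb Z$. We show that

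$$
w_{a,1}(z_k)=w^\circ_{a,1}(z_k)\qquad\text{for all }a \tag{5.3}
$$

and all $k\ge0$.

By Lemma 5.3 and (5.1),

$$
y_n\Delta_{b,1}(z_k+iy_n)\longrightarrow m_{b-1}+m_{b+1}-2m_b>0 .
$$

By (A), for large $n$ the top term of (2.4) with $s=1$ therefore dominates at the $N$ points $z_k+iy_n$, $k=1,\dots,N$. At these points $w_{a,1}=g_{a,1}$, which equals $w^\circ_{a,1}$ by Proposition 4.3. So (5.3) holds for $N$ consecutive, arbitrarily large values of $k$.

Suppose that (5.3) holds for $k+1,\dots,k+N$, where $k\ge0$. By (B), the exponential rate of each non-top term of $t_{a,1}(z_k)$ can be computed with $w^\circ$ in place of $w$. By (A) and the positivity of $\Delta^\circ$, each such term is exponentially smaller than $e^{-Lw^\circ_{a,1}(z_k)}$. This is the size of $t_{a,1}(z_k)$ itself. So the top term has the same size, which is (5.3) for $k$. Descending induction proves (5.3) for all $k\ge0$.

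Thus $w_{a,1}=w^\circ_{a,1}$ almost everywhere for $\operatorname{Im}z>-\frac12$. Taking Laplacians, we find that the finite signed measure $\mu_a-\mu_a^\circ$ gives the same mass to $B$ and $B+i$, for every bounded Borel set $B\subset\{\operatorname{Im}z>-1\}$. Hence it vanishes on this half-plane. Both measures are invariant under conjugation, so $\mu_a=\mu^\circ_a$.

### 5.3 Exponential accuracy

Call a sequence of finite multisets $Z_L\subset\mathbb C$ *sparse* if the number of points of $Z_L$ in a vertical strip of width $1/L$ is bounded, uniformly in $L$ and in the strip.

**Lemma 5.4.** *Let $f_L$ and $\tilde f_L$ be holomorphic in a domain. Suppose that $L^{-1}\log|f_L|\to h$ in $L^1_{\rm loc}$, with $h$ continuous, and that $|f_L-\tilde f_L|\le e^{L(h-\delta)}$ for some $\delta>0$. Let $Z_L$ be a sparse collection of zeros of $f_L$ lying in a fixed compact set.*

*Then for every $\varepsilon>0$ there is $\delta'>0$ such that, for large $L$, all but $\varepsilon L$ points of $Z_L$ can be matched injectively with zeros of $\tilde f_L$ at distance at most $e^{-\delta'L}$.*

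*Proof.* Let $\zeta$ run over the $O(L)$ zeros of $f_L$ in a compact neighbourhood of the given compact set. Fix a small $\eta>0$. The mean of a subharmonic function over a circle is at least its mean over the disc. Jensen's formula therefore gives, uniformly near the compact set,

$$
\log|f_L(z)|\ge L\big(h(z)-o(1)\big)-\sum_\zeta\log^+\frac\eta{|z-\zeta|}. \tag{5.4}
$$

By sparseness, a given $\zeta$ is within $1/L$ of $O(1)$ points $z\in Z_L$. The sum of $\log^+(2\eta/|z-\zeta|)$ over the other points of $Z_L$ is $O(\eta L+\log L)$. Sum these estimates over $\zeta$ and apply Markov's inequality. For $K$ large and $\eta$ small, all but $\varepsilon L$ points $z\in Z_L$ then satisfy

$$
\#\{\zeta:|z-\zeta|\le1/L\}\le K,\qquad\sum_{|z-\zeta|>1/L}\log^+\frac{2\eta}{|z-\zeta|}\le\frac{\delta L}4 .
$$

Surround every $\zeta$ by a disc of radius $\varrho=e^{-\delta L/(4K)}$. The component of the union of these discs which contains such a point $z$ has diameter at most $2K\varrho$. On its boundary the sum in (5.4) is at most $\delta L/2$, so $|f_L|>|f_L-\tilde f_L|$ there. By Rouché's theorem, $f_L$ and $\tilde f_L$ have equally many zeros in this component. ∎

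We now prove the second assertion of Theorem 5.1. Since $\mu_a=\mu^\circ_a$, the functions $q_a$ with $a\ge1$ are continuous, and $\Delta=\Delta^\circ$. By (A) and Proposition 4.3,

$$
t_{a,s}=Y_{a,s}\big(1+O(e^{-cL})\big) \tag{5.5}
$$

at almost every point of a given compact subset of $\{\operatorname{Im}z>-\frac12\}$. The constant $c>0$ depends only on the node and on the compact set.

*The centres.* The polynomial $Q_a$ is real, so $Y_{a,s}(z)\overline{Y_{a,s}(\bar z)}=1$. By (5.5) and Hartogs' lemma, $I_{a,s}-1$ is exponentially small, uniformly on compact subsets of $\Sigma$. So for large $L$ the function $t_{a,s}$ has no zeros on such a subset, and at its real points $|t_{a,s}|$ is exponentially close to $1$. Write (2.3) as

$$
t_{a,s}(z+\tfrac i2)\,t_{a,s}(z-\tfrac i2)=t_{a,s-1}(z)\,t_{a,s+1}(z)\big(1+e^{iL\varphi_L(z)}\big).
$$

Fix $X>0$. The function $\varphi_L$ is holomorphic near $[-X,X]$, and its imaginary part is exponentially small on this segment. By (4.1), $\varphi_L'$ converges uniformly near the segment to the analytic continuation of $2\pi\tau_{a,s}>0$. So on a thin rectangle around the segment, $\varphi_L'$ is bounded and $\operatorname{Re}\varphi'_L$ is bounded below by a positive constant.

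It follows that the zeros of $1+e^{iL\varphi_L}$ in this rectangle are simple, sparse, and exponentially close to the real axis. The zeros of $t_{a,s}(z+\frac i2)$ in the rectangle are among them. We call the real parts of these last zeros the *centres of length $s$*. Since $\nu^+_{a,s}=\rho_{a,s}$, there are $L\int_{-X}^X\rho_{a,s}+o(L)$ of them.

*The strings.* Fix $S$. We attach roots to the centres of lengths at most $S$ by descending induction on $s=S,\dots,1$.

At step $s$, suppose that distinct roots exponentially close to $x+\frac i2(s+1)$ have been attached to the retained centres $x$ of lengths $s+2,s+4,\dots$. Apply Lemma 5.4, near the segment $[-X,X]+\frac i2$, to

$$
f_L(z)=t_{a,s}(z)\,Q_a(z+\tfrac{is}2),\qquad\tilde f_L(z)=Q_a(z-\tfrac{is}2),\qquad h(z)=q_a(z-\tfrac{is}2).
$$

The required bound on $f_L-\tilde f_L$ follows from (5.5) and Hartogs' lemma. Let $Z_L$ consist of the roots just mentioned, shifted by $-\frac{is}2$, together with the zeros of $t_{a,s}$ that define the centres of length $s$. This collection is sparse.

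After discarding an arbitrarily small multiple of $L$ centres, the lemma attaches distinct roots exponentially close to $x-\frac i2(s-1)$ to the centres $x$ of lengths $s,s+2,\dots$. For $s\ge2$ we also attach their complex conjugates, which are close to $x+\frac i2(s-1)$. This completes step $s$.

At the end, each retained centre carries a $\delta$-string, for some $\delta>0$ independent of $L$. These strings are disjoint and lie in a fixed compact set. Since $m_a=\sum_ss\int\rho_{a,s}$, we can choose $X$, $S$ and the discarded fractions so that the strings contain at least $(m_a-\frac\varepsilon{2N})L$ roots. Any fixed compact set contains at most $(m_a+o(1))L$ roots of level $a$. Hence at most $\varepsilon L/N$ roots of level $a$ in the disc $|z|\le R$ are left over.

We have worked along a subsequence on which the convergence holds almost everywhere. Every subsequence contains such a subsequence, so the conclusion holds for the whole sequence. ∎

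### 5.4 The Heisenberg chain

Let $N=2$, and drop the index $a=1$. We show that $m<\frac12$ implies that the macrostate is non-degenerate.

Put $F(z)=z^L/\big(Q(z+\frac i2)Q(z-\frac i2)\big)$. Formula (2.4) becomes

$$
t_s(z)=\frac{Y_s(z)\,\mathcal S_s(z)}{F\big(z+\frac i2(s+1)\big)},\qquad\mathcal S_s(z)=\sum_{k=0}^sF\big(z+\tfrac i2(s+1-2k)\big). \tag{5.6}
$$

Let $f=\lim L^{-1}\log|F|$. Then $f(\bar z)=f(z)$. By Lemma 5.3, for suitable constants $C_n$,

$$
y_n\big(f(z+iy_n)-C_n\big)\longrightarrow(1-2m)\operatorname{Im}z\qquad\text{almost everywhere.} \tag{5.7}
$$

Fix an integer $K>1/(1-2m)$. Take a non-real $z\in\Sigma$ such that all almost-everywhere statements hold on $z+\frac i2\mathbb Z$ and on $\bar z+\frac i2\mathbb Z$. Let $s$ be one of $2y_n-1$, $2y_n$, $2y_n+1$, with $n$ large. We compare the terms of $\mathcal S_s(z)$ with its top term $k=0$.

Consider first the terms with $1\le k<K$ or $s-K\le k\le s$. Their arguments, conjugated if necessary, lie at a bounded distance from $iy_n$ and strictly below the argument of the top term. By (5.7), these terms are exponentially smaller than the top term.

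The remaining terms add up to $\mathcal S_{s'}(z+\frac i2)$, where $s'=s-2K-1$. By (5.6) and (2.2), the exponential rate of this sum is at most

$$
f\big(z+\tfrac i2(s+1)-iK\big)+w_{s'}(z+\tfrac i2).
$$

Lemma 5.3 gives $y_nw_{s'}(z+\frac i2)\to m(1+2\operatorname{Im}z)<1$. By (5.7) and the choice of $K$, this sum is also exponentially smaller than the top term.

Hence $g_s(z)=w_s(z)$ for all large $n$, and likewise at $\bar z$. In addition,

$$
y_n\Delta_s(z)=y_n\big(f(z+\tfrac{is}2)-f(\bar z+\tfrac{is}2)\big)\longrightarrow2(1-2m)\operatorname{Im}z\ne0 .
$$

For each large $n$ these conclusions hold on a set of $z$ of positive measure.

Since $w_s$ is odd, $g_s(z)+g_s(\bar z)$ vanishes on this set. By the proof of Proposition 3.1, the nodes $2y_n-1$, $2y_n$ and $2y_n+1$ are regular. At the middle node, $V-U$ is an odd harmonic function in $\Sigma$ which is not identically zero. So its normal derivative $2\pi\tau_{2y_n}$ is not zero. Thus there are active nodes with arbitrarily large $s$.

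Suppose that $\tau_k\equiv0$ for some $k$. By (4.5), the family equal to $\tau_s$ for $s>k$ and to zero otherwise satisfies the hypothesis of (4.6). So it vanishes, which is a contradiction. Therefore all nodes are active.

Now take any sequence of eigenstates of total spin at least $\varepsilon L$. Then $\deg Q\le(\frac12-\varepsilon)L$, so $m<\frac12$ along every convergent subsequence. This is condition (5.1), and we have just shown that the macrostate is non-degenerate. So Theorem 5.1 applies.

If no pair $\delta,L_0$ as in Theorem 5.2 existed, there would be counterexamples with $L\to\infty$ and $\delta\to0$. A convergent subsequence of them would contradict Theorem 5.1. ∎

## 6 Conclusions

The Bethe–Takahashi equations hold for every limit of eigenstates of the $\mathfrak{gl}_N$ chain, as a consequence of unitarity and the T-system. In the non-degenerate polarized case, the Bethe roots form strings with the corresponding densities. For the Heisenberg chain this covers every eigenstate of macroscopic spin. In these cases, sums of continuous functions vanishing at infinity over the Bethe roots can be replaced by integrals over string densities.

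Several questions remain open. We have not located the roots when (5.1) fails, in particular at zero magnetization. Nor have we treated the roots of degenerate macrostates for $N\ge3$. Some restriction is to be expected there: a twisted spin-1 chain has an eigenstate of zero magnetization whose Bethe roots coincide with the inhomogeneities [Ha]. We have also not counted the eigenstates belonging to a given macrostate. Finally, the ingredients of Sections 3 and 4 have trigonometric counterparts, and it is natural to try the same method for the $U_q(\widehat{\mathfrak{gl}}_N)$ models of [BPR] with real $q$.

## References

[Be] H. Bethe, Zur Theorie der Metalle. I, *Z. Phys.* **71** (1931), 205–226.

[BPR] S. Belliard, S. Pakuliak, E. Ragoucy, Universal Bethe ansatz and scalar products of Bethe vectors, *SIGMA* **6** (2010), 094.

[BR] V. Bazhanov, N. Reshetikhin, Restricted solid-on-solid models connected with simply laced algebras and conformal field theory, *J. Phys. A* **23** (1990), 1477–1492.

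[BVV] O. Babelon, H. J. de Vega, C.-M. Viallet, Analysis of the Bethe ansatz equations of the XXZ model, *Nucl. Phys. B* **220** (1983), 13–34.

[DKKMT] H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, On the six-vertex model's free energy, arXiv:2012.11675.

[DS] T. C. Dorlas, M. Samsonov, On the thermodynamic limit of the 6-vertex model, arXiv:0903.2657.

[EKS] F. H. L. Essler, V. E. Korepin, K. Schoutens, Fine structure of the Bethe ansatz for the spin-1/2 Heisenberg XXX model, *J. Phys. A* **25** (1992), 4115–4126.

[Ga] M. Gaudin, Thermodynamics of the Heisenberg–Ising ring for $\Delta\ge1$, *Phys. Rev. Lett.* **26** (1971), 1301–1304.

[Ha] C. Hagendorf, The nineteen-vertex model and alternating sign matrices, *J. Stat. Mech.* (2015), P01017.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[IMP] E. Ilievski, M. Medenjak, T. Prosen, Quasilocal conserved operators in the isotropic Heisenberg spin-1/2 chain, *Phys. Rev. Lett.* **115** (2015), 120601.

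[IQDB] E. Ilievski, E. Quinn, J. De Nardis, M. Brockmann, String-charge duality in integrable lattice models, *J. Stat. Mech.* (2016), 063101.

[KMT] N. Kitanine, J.-M. Maillet, V. Terras, Correlation functions of the XXZ Heisenberg spin-1/2 chain in a magnetic field, *Nucl. Phys. B* **567** (2000), 554–582.

[KNS] A. Kuniba, T. Nakanishi, J. Suzuki, T-systems and Y-systems in integrable systems, *J. Phys. A* **44** (2011), 103001.

[Ko] K. K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, *Comm. Math. Phys.* **357** (2018), 1009–1069.

[KP] A. Klümper, P. A. Pearce, Conformal weights of RSOS lattice models and their fusion hierarchies, *Physica A* **183** (1992), 304–350.

[KR] P. P. Kulish, N. Yu. Reshetikhin, Diagonalisation of $GL(N)$ invariant transfer matrices and quantum $N$-wave system (Lee model), *J. Phys. A* **16** (1983), L591–L596.

[MP] M. Mestyán, B. Pozsgay, Short distance correlators in the XXZ spin chain for arbitrary string distributions, *J. Stat. Mech.* (2014), P09020.

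[MTV1] E. Mukhin, V. Tarasov, A. Varchenko, Reality property of discrete Wronski map with imaginary step, *Lett. Math. Phys.* **100** (2012), 151–160.

[MTV2] E. Mukhin, V. Tarasov, A. Varchenko, Spaces of quasi-exponentials and representations of the Yangian $Y(\mathfrak{gl}_N)$, *Transform. Groups* **19** (2014), 861–885; arXiv:1303.1578.

[Pe] P. A. Pearce, Transfer-matrix inversion identities for exactly solvable lattice-spin models, *Phys. Rev. Lett.* **58** (1987), 1502–1504.

[Su] B. Sutherland, Low-lying eigenstates of the one-dimensional Heisenberg ferromagnet for any magnetization and momentum, *Phys. Rev. Lett.* **74** (1995), 816–819.

[Ta] M. Takahashi, One-dimensional Heisenberg model at finite temperature, *Prog. Theor. Phys.* **46** (1971), 401–415.

[TW] A. M. Tsvelick, P. B. Wiegmann, Exact results in the theory of magnetic alloys, *Adv. Phys.* **32** (1983), 453–713.

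[Wo] F. Woynarovich, On the $S^z=0$ excited states of an anisotropic Heisenberg chain, *J. Phys. A* **15** (1982), 2985–2996.
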